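# Chow motives of flops and of Calabi–Yau phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ and $Y$ be smooth varieties, or Deligne–Mumford stacks, which are $K$-equivalent over a base $S$. We prove that their (orbifold) Chow motives are isomorphic as soon as their fibres over $S$ have finite dimensional motives. Nothing is assumed about the motives of $X$, $Y$ or $S$. This establishes Wang's conjecture, in every dimension, for crepant variations of GIT quotients of a smooth variety by any reductive group, for toroidal and spherical flops, and for flops with tilting bundles. It also shows that all orbifold phases of a Calabi–Yau gauged linear sigma model have the same motive. In particular, the isomorphism predicted by Orlov exists between any two geometric phases.

**Contents**

1. Introduction
2. Motives over a base
3. A Krull–Schmidt theorem
4. $K$-equivalence
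5. Fibres of Tate type
6. Phases

References

## 1. Introduction

We first describe two conjectures and what is known about them. We then state our results, say where they stop, and give a plan of the paper. The ground field $k$ has characteristic $0$, and all motives and Chow groups have rational coefficients.

### Motivation

Smooth projective varieties $X$, $Y$ are *$K$-equivalent* if there are a smooth projective $Z$ and birational morphisms $Z\to X$, $Z\to Y$ with $K_{Z/X}=K_{Z/Y}$. Birational Calabi–Yau varieties are the basic example. By work of Batyrev, Kontsevich and others, $X$ and $Y$ have the same Hodge numbers. More is expected:

(1) (Wang [Wa, §3]) $K$-equivalent varieties have isomorphic Chow motives.

(2) (Orlov [Or]) Derived equivalent varieties have isomorphic Chow motives.

Conjecture (1) is known for ordinary and Mukai flops [LLW], for several stratified Mukai flops [FW] and for hyperkähler varieties [Ri]. For semismall resolutions it follows from [dCM]. Rampazzo and Zhang [RZ] recently proved it when both morphisms are blow-ups of a smooth connected centre, and treated the associated pairs of zero loci. Zargar [Za] derives the general case from conjectures on the category of motives.

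Many test cases for (2) are pairs of *phases* of a gauged linear sigma model [BFK], [FK]. They need not be birational. For gauge group $\mathbb G_m$, the cohomology groups of the phases were identified in [CR] and [CN].

The difficulty in (1) is cancellation. Motivic integration gives an identity in a Grothendieck group, and Chow motives are not known to be determined by their classes. They would be if they were finite dimensional in the sense of Kimura [Ki], but this is known for few varieties.

Now consider a flop of a $\mathbb P^r$-bundle over a variety $T$. The motives of $X$ and $T$ can be as complicated as we like, yet all the change takes place in projective spaces. This suggests that we cancel over the base of the contraction, and ask for finite dimensionality only along the fibres.

### Main results

Write $h_S(X)$ for the Chow motive of $X$ relative to $S$, in the sense of [CH].

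**Theorem 1** (See 4.4 for the precise statement). *Let $X$, $Y$ be smooth, projective over $S$, and $K$-equivalent over $S$. Suppose that all fibres of $X\to S$ and $Y\to S$ have finite dimensional motives. Then $h_S(X)\cong h_S(Y)$. The same holds for Deligne–Mumford stacks and their orbifold motives.*

The fibres may be singular, and 3.1 explains what finite dimensionality means for them. When $S$ is projective, the theorem gives $h(X)\cong h(Y)$.

**Theorem 2** (See §5). *The hypothesis on the fibres of $X\to S$ is satisfied in each of the following cases.*

*(a) $S$ is a good quotient of a smooth variety by a reductive group, and $X$ is the GIT quotient for a generic linearisation.*

*(b) The morphism is, étale locally, a base change of a toric or spherical morphism.*

*(c) $X$ has a tilting bundle locally over $S$.*

Hence (1) holds unconditionally whenever each of $X\to S$ and $Y\to S$ is of one of these kinds. There is no restriction on the dimension, on the size of the fibres, or on the number of walls between the two models.

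**Theorem 3** (See 6.2 and 6.4). *All orbifold phases of a Calabi–Yau gauged linear sigma model, with any reductive gauge group, have isomorphic motives. The Calabi–Yau varieties or orbifolds defined by two geometric phases have isomorphic (orbifold) Chow motives.*

We do not prove (1) or (2) in general. We do not know that the fibres of an arbitrary flopping contraction have finite dimensional motives. Phases with positive dimensional stabilisers are not treated.

The main tool is Theorem 3.5: a relative Chow motive with finite dimensional stalks is determined by the numerical classes of those stalks. The closest earlier result is due to Wildeshaus [Wi], who proves that suitable categories of relative Chow motives of abelian type are semiprimary. The idea of comparing two resolutions by applying Krull–Schmidt to their direct images appears, for sheaves, in [HW].

### Summary of contents

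§2 collects the facts on relative motives that we use. In §3 we prove the Krull–Schmidt theorem and the criterion for isomorphism. In §4 we combine the criterion with Yasuda's change of variables formula and obtain Theorem 1. Theorem 2 is proved in §5, and Theorem 3 in §6.

## 2. Motives over a base

This section fixes notation and recalls known results. It ends with two lemmas, one on generic stalks and one on quotient singularities.

### Reminder of mixed motives and weights

The base $S$ is a quasiprojective $k$-scheme. We write $DM(S)$ for the category of constructible Beilinson motives [CD], with unit $\mathbb Q_S$, and put $\mathbb L=\mathbb Q(-1)[-2]$. For $p:X\to S$ proper, put $h_S(X)=p_*\mathbb Q_X$.

For a variety $a:X\to\operatorname{Spec}F$ and a closed subset $C$ with open complement $j$, put
$$R\Gamma(X)=a_*\mathbb Q,\qquad R\Gamma(X,C)=a_*j_!\mathbb Q .$$
If $X$ is smooth and projective, $R\Gamma(X)$ is its Chow motive $h(X)$.

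We use the following facts.

(1) $DM$ is idempotent complete and has the six operations, with localisation and proper base change. It satisfies *continuity*: objects, morphisms and equalities at a generic point spread out to an open neighbourhood [CD]. Hence a motive $M$ vanishes if its stalks $s^*M$ vanish at all scheme points $s\in S$. The *support* of $M$ is the closure of the set of points with nonzero stalk.

(2) Over a field $F$, every object is dualisable. For any extension $F'/F$, the functor $DM(F)\to DM(F')$ is faithful, by continuity, specialisation and transfer.

(3) $DM(S)$ has a weight structure [He], [Bo2]. The functors $f^*$, $f_!$ preserve weights $\le0$, and $f_*$, $f^!$ preserve weights $\ge 0$. If $M$ has weights $\le0$ and $N$ has weights $\ge0$, then $\operatorname{Hom}(M,N[1])=0$.

(4) The objects of weight $0$ form the category $CH\mathcal M(S)$ of Chow motives over $S$. They are the summands of finite sums of objects $h_S(X)\otimes\mathbb L^i$, with $X$ smooth over $k$ and projective over $S$. By [Ji] this is the category of Corti and Hanamura [CH]. In particular, for $X$, $Y$ of dimension $n$,
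$$\operatorname{Hom}\bigl(h_S(X),h_S(Y)\bigr)=CH_n(X\times_SY).$$

(5) Over a field there is an exact weight complex functor $t:DM(F)\to K^b(CH\mathcal M(F))$, which is the identity on Chow motives. An endomorphism $f$ with $t(f)=0$ is nilpotent [Bo1, Theorem 3.3.1 and §6].

(6) The category $\mathcal M(F)$ of numerical motives is abelian and semisimple, with finite dimensional Hom spaces [Ja].

Let $\nu(M)$ be the image of $t(M)$ in $K^b(\mathcal M(F))$, and let $\chi(M)\in K_0(\mathcal M(F))$ be its class.

### Two lemmas

**2.1 Lemma.** *Let $M,N\in CH\mathcal M(S)$, and let $s$ be a generic point of the support of $M\oplus N$. Then $s^*M$ and $s^*N$ are Chow motives, not both zero, and*
$$\operatorname{Hom}(M,N)\to\operatorname{Hom}(s^*M,s^*N)$$
*is surjective.*

*Proof.* Let $i$ be the inclusion of the support. Then $M=i_*i^*M$, and $i^*M=i^!M$ has weight $0$ by (3). The same holds for $N$. So we may assume that the support is $S$.

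The stalks at $s$ are then Chow motives by (4), and are not both zero by continuity. A morphism between them extends to an open neighbourhood of $s$. If $i'$ is the inclusion of the complement, the obstruction to extending it to $S$ lies in $\operatorname{Hom}(i'^*M,i'^!N[1])$. This group is zero by (3). ∎

We say that a variety has *quotient singularities* if it is étale locally the quotient of a smooth variety by a finite group.

**2.2 Lemma.** *Let $a:X\to\operatorname{Spec}F$ have quotient singularities and pure dimension $d$. The fundamental class gives an isomorphism $\mathbb Q_X\cong a^!\mathbb Q\otimes\mathbb L^d$. Consequently:*

*(i) $\mathbb Q_X$ has weight $0$;*

*(ii) $\operatorname{Hom}(\mathbb L^m,R\Gamma(X))=CH_{d-m}(X)$;*

*(iii) if $i:Z\to X$ is closed of pure codimension $c$, and $Z$ has quotient singularities, then $i^!\mathbb Q_X\cong\mathbb Q_Z\otimes\mathbb L^c$.*

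*Proof.* The first assertion is étale local, so let $q:U\to U/\Gamma=X$ be a finite quotient with $U$ smooth. Looking at geometric stalks gives $\mathbb Q_X=(q_*\mathbb Q_U)^\Gamma$. Dually, $a^!\mathbb Q=(q_*q^!a^!\mathbb Q)^\Gamma$. Up to a nonzero scalar on each component, our map is the invariant part of the purity isomorphism on $U$.

Now (i) follows from (3), (ii) from the description of Borel–Moore motivic homology by Chow groups, and (iii) from the isomorphisms for $X$ and $Z$. ∎

## 3. A Krull–Schmidt theorem

We define the finiteness condition and study it first over a field, then over $S$. The aim is the criterion 3.5, which is the only result of this section needed later.

### Finite motives over a field

**3.1 Definition.** A motive $M\in DM(F)$ is *finite* if, for some extension $F'/F$, the motive $M_{F'}$ lies in the thick subcategory generated by the finite dimensional Chow motives [Ki]. A motive over $S$ is *fibrewise finite* if all its stalks are finite.

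Both notions are stable under cones, summands and Tate twists. For example, $R\Gamma(C)$ is finite if $C$ is proper and is geometrically stratified by varieties $\mathbb A^a\times\mathbb G_m^b$.

**3.2 Lemma.** *Let $M,N\in DM(F)$ be finite.*

*(i) $\operatorname{End}(M)$ has a nil ideal of finite codimension. Hence every endomorphism is algebraic over $\mathbb Q$, and the number of nonzero terms in a direct sum decomposition of $M$ is bounded.*

*(ii) If $M$, $N$ are Chow motives and $\chi(M)=\chi(N)$, then $M\cong N$.*

*Proof.* Choose one $F'$ for both motives. Bounded complexes of finite dimensional motives form, up to homotopy equivalence, a thick subcategory of $K^b(CH\mathcal M(F'))$. So $t(M_{F'})$ is represented by such a complex.

Let $f\in\operatorname{End}(M_{F'})$ satisfy $\nu(f)=0$. Lifting a null homotopy, we represent $t(f)$ by a chain map whose components are numerically trivial. These are nilpotent by [Ki, Proposition 7.5]. So $t(f)$ is nilpotent, and then so is $f$, by (5).

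Thus the kernel of $\nu$ on $\operatorname{End}(M_{F'})$ is nil. It has finite codimension by (6). Since $\operatorname{End}(M)$ is a subalgebra by (2), this proves (i).

In (ii), the numerical motives are isomorphic by (6). Choose $u:M\to N$ and $v:N\to M$ which are inverse modulo numerical equivalence. The endomorphisms $1-vu$ and $1-uv$ remain numerically trivial over $F'$, so they are nilpotent. Hence $u$ is invertible. ∎

### Fibrewise finite motives

The next lemma prevents a motive from having summands supported on infinitely many different subvarieties.

**3.3 Lemma.** *For every $M\in DM(S)$ there are finitely many points $s_1,\dots,s_m$ such that each nonzero summand of $M$ has nonzero stalk at some $s_i$.*

*Proof.* By (1) and (2), there is a finite stratification of $S$, with smooth connected strata, such that $M$ is dualisable on each stratum. We take the generic points of the strata. It suffices to prove that a dualisable motive $K$ on a smooth connected $U$ is zero if its generic stalk is zero.

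Suppose not, and let $i:Z\to U$ be the support. By continuity $Z\ne U$. Shrinking $U$ around a generic point of $Z$, we may assume that $Z$ is smooth and connected, of codimension $c\ge1$.

The canonical map $i^!\mathbb Q=\mathbb L^c\to i^*\mathbb Q$ is an element of $CH^c(Z)$. After shrinking again it is zero. Since $K$ is dualisable, the canonical map $i^!K\to i^*K$ is the tensor product of this map with $i^*K$, so it is zero too. But it is an isomorphism, because $K$ is supported on $Z$. Hence $K$ vanishes near a point of its support, which is absurd. ∎

**3.4 Proposition.** *A fibrewise finite motive $M\in DM(S)$ is a finite direct sum of indecomposable objects. Each endomorphism of an indecomposable summand is nilpotent or invertible, so its endomorphism ring is local.*

*Proof.* **Step 1.** By 3.3 and 3.2(i), the number of nonzero terms in a decomposition of $M$ is bounded. A decomposition with the largest number of terms has indecomposable summands.

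**Step 2.** We show that every $f\in\operatorname{End}(M)$ is algebraic, by noetherian induction on $S$. By 3.2(i) and continuity, there are a nonempty open $j:U\to S$ and a nonzero polynomial $A$ with $j^*A(f)=0$. Let $i$ be the inclusion of the complement. By induction, $i^*B(f)=0$ for some nonzero polynomial $B$.

The triangle $j_!j^*M\to M\to i_*i^*M$ shows that $A(f)$ factors through $M\to i_*i^*M$. The composite of $B(f)$ with this last map is zero. Hence $A(f)B(f)=0$.

**Step 3.** Let $f$ be an endomorphism of an indecomposable summand. By Step 2, $\mathbb Q[f]$ is a finite dimensional commutative algebra. It has no idempotents other than $0$ and $1$, so $f$ is nilpotent or invertible. ∎

**3.5 Theorem.** *Let $M,N\in CH\mathcal M(S)$ be fibrewise finite. If $\chi(s^*M)=\chi(s^*N)$ for all $s\in S$, then $M\cong N$.*

*Proof.* Write $M=\bigoplus M_i$ and $N=\bigoplus N_j$ as in 3.4. Removing a pair of isomorphic summands preserves the hypothesis. So we may assume that no $M_i$ is isomorphic to any $N_j$, and we must show that $M=N=0$.

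Suppose otherwise, and let $s$ be a generic point of the support of $M\oplus N$. By 2.1 and 3.2(ii), $s^*M$ and $s^*N$ are isomorphic and nonzero. By 2.1 again, there are $u:M\to N$ and $v:N\to M$ with $s^*(vu)=1$.

Choose $i$ with $s^*M_i\neq0$. The component $M_i\to M_i$ of $vu$ is the identity at $s$. It is therefore not nilpotent, so it is invertible. This component is a sum of composites $M_i\to N_j\to M_i$. Since $\operatorname{End}(M_i)$ is local, one of them is invertible. Then $M_i$ is a summand of the indecomposable object $N_j$, so $M_i\cong N_j$, a contradiction. ∎

## 4. $K$-equivalence

We define the relative orbifold motive, recall what motivic integration says about its stalks, and prove Theorem 1. A reader interested only in varieties can ignore the twisted sectors.

### Orbifold motives

By an *orbifold over $S$* we mean a smooth, connected, separated Deligne–Mumford stack $\mathcal X$ over $k$, with a morphism to $S$ making its coarse space $X$ projective over $S$.

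The cyclotomic inertia stack of $\mathcal X$ parametrises representable morphisms $B\mu_r\to\mathcal X$, for all $r\geq1$. It is smooth and has finitely many connected components $\mathcal X_\alpha$. Their coarse spaces $X_\alpha$ are finite over $X$ and have quotient singularities. If $\mu_r$ acts on the tangent space of $\mathcal X$ with weights $0\le a_i<r$, the *age* of the component is $a(\alpha)=\sum a_i/r$.

**4.1 Definition.** The *orbifold motive* of $\mathcal X$ over $S$ is
$$h_S^{orb}(\mathcal X)=\bigoplus_\alpha h_S(X_\alpha)\otimes\mathbb L^{a(\alpha)}.$$
When fractional ages occur, this stands for the family of motives
$$h_S^\theta(\mathcal X)=\bigoplus_{a(\alpha)\in\theta+\mathbb Z}h_S(X_\alpha)\otimes\mathbb L^{a(\alpha)-\theta},\qquad\theta\in[0,1)\cap\mathbb Q.$$

These lie in $CH\mathcal M(S)$ by 2.2(i). For a variety, $h^{orb}_S(X)=h_S(X)$.

Orbifolds $\mathcal X$, $\mathcal Y$ are *$K$-equivalent over $S$* if there are a smooth Deligne–Mumford stack $\mathcal Z$ and proper birational $S$-morphisms $\mathcal Z\to\mathcal X$, $\mathcal Z\to\mathcal Y$ with $K_{\mathcal Z/\mathcal X}=K_{\mathcal Z/\mathcal Y}$. The morphisms need not be representable.

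### Reminder of motivic integration

For a field $F$, let $\widehat K(F)$ be the coefficient ring of [Ya2], obtained from $K_0(\mathrm{Var}_F)$ as follows. One imposes $[Y]=[T]\mathbb L^n$ whenever there is a morphism $Y\to T$ whose geometric fibres are universally homeomorphic to finite quotients of $\mathbb A^n$. One then adjoins fractional powers of $\mathbb L^{\pm1}$. Finally one completes along the subgroups generated by the classes $[T]\mathbb L^e$ with $\dim T+e\le -m$.

**4.2 Theorem** (Yasuda; [Ya1], [Ya2, Theorem 1.1]). *Let $f:\mathcal Z\to\mathcal X$ be a proper birational morphism of smooth Deligne–Mumford stacks of pure dimension over $F$, and let $C\subset X$ be closed. Then*
$$\sum_\alpha[X_\alpha\times_XC]\,\mathbb L^{a(\alpha)}\in\widehat K(F)$$
*depends only on $\mathcal Z$, on $K_{\mathcal Z/\mathcal X}$ and on $f^{-1}C$.*

Indeed, the sum is the shifted volume of the twisted arcs centred on $C$, and the change of variables formula rewrites it as an integral on $\mathcal Z$. For varieties this is the theorem of Kontsevich and Denef–Loeser.

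### The main theorem

**4.3 Lemma.** *If $\mathcal X$ and $\mathcal Y$ are $K$-equivalent over $S$, then*
$$\chi\bigl(s^*h_S^\theta(\mathcal X)\bigr)=\chi\bigl(s^*h_S^\theta(\mathcal Y)\bigr)$$
*for all $s\in S$ and all $\theta$.*

*Proof.* **Step 1.** Extend scalars to $F=k(s)$, so that $s$ gives a rational point. Applying 4.2 to the fibres over this point, we get
$$\sum_\alpha[X_{\alpha,s}]\,\mathbb L^{a(\alpha)}=\sum_\beta[Y_{\beta,s}]\,\mathbb L^{a(\beta)}\quad\text{in }\widehat K(F).\tag{$*$}$$

For a variety $a:T\to\operatorname{Spec}F$, put $\chi_c(T)=\chi(a_!\mathbb Q)$. This is additive in $T$. Fix $\theta$ and a simple numerical motive $P$. Define $\lambda([T]\mathbb L^e)$ to be the multiplicity of $P$ in $\chi_c(T)\mathbb L^{e-\theta}$ if $e\in\theta+\mathbb Z$, and $0$ otherwise. We check that $\lambda$ is defined on $\widehat K(F)$.

**Step 2.** Let $q:Y\to T$ be as in the extra relation. Over a generic point of $T$, the fibre is geometrically irreducible of dimension $n$. Its fundamental class gives a trace map $q_!\mathbb Q\to\mathbb L^n$ at that point. This map is an isomorphism over the algebraic closure, hence at the point, hence on an open set. Noetherian induction gives $\chi_c(Y)=\chi_c(T)\mathbb L^n$.

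**Step 3.** Write $P$ as a summand of the numerical motive of $h(T_0)\otimes\mathbb L^j$. For smooth projective $T$ and an integer $e$,
$$\operatorname{Hom}\bigl(h(T_0)\otimes\mathbb L^j,\,h(T)\otimes\mathbb L^e\bigr)=CH^{\dim T_0+j-e}(T_0\times T).$$
This vanishes if $\dim T+e<j$. By resolution of singularities, the class of any variety is a combination of classes of smooth projective varieties of no larger dimension. So $\lambda$ vanishes on the $m$-th subgroup for large $m$, and extends to the completion.

Applying $\lambda$ to $(*)$ for every $P$, and using proper base change, we obtain the lemma. ∎

**4.4 Theorem.** *Let $\mathcal X$, $\mathcal Y$ be orbifolds, $K$-equivalent over $S$. Assume that all $h_S(X_\alpha)$ and $h_S(Y_\beta)$ are fibrewise finite. Then*
$$h_S^{orb}(\mathcal X)\cong h^{orb}_S(\mathcal Y)\quad\text{in }CH\mathcal M(S).$$

*Proof.* For each $\theta$, apply 3.5, whose numerical hypothesis holds by 4.3. ∎

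**4.5 Corollary.** *In 4.4, suppose that $\mathcal X=X$ and $\mathcal Y=Y$ are varieties.*

*(i) $R\Gamma(X\times_SS')\cong R\Gamma(Y\times_SS')$ for every variety $S'$ over $S$. In particular $X$ and $Y$ have isomorphic Chow groups and higher Chow groups, and $h(X)\cong h(Y)$ if $S$ is projective.*

*(ii) If $X\to S$ is birational, the isomorphism can be taken to be $[\overline\Gamma]+\gamma$. Here $\overline\Gamma$ is the closure of the graph of $X\dashrightarrow Y$, and each component of $\gamma$ has positive dimensional fibres over both $X$ and $Y$.*

*Proof.* For (i), pull back to $S'$ and push forward to the point.

For (ii), choose a dense open $U\subset S$ over which both morphisms are isomorphisms. Over $U$, our isomorphism is a nonzero element of $CH_n(U)=\mathbb Q$, where $n=\dim X$. Rescale it to be $1$. It then differs from $[\overline\Gamma]$ by an $n$-cycle lying over $S\setminus U$. The components of this cycle have images of dimension $<n$ in $X$ and in $Y$. ∎

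Part (ii) is the shape of correspondence predicted in [Wa, §3]. We make no claim that it is canonical.

## 5. Fibres of Tate type

We verify the hypothesis of 4.4 in the three cases of Theorem 2. The case of GIT quotients is the longest, and the only one used in §6.

### Variation of GIT

Let a reductive group $G$, not necessarily connected, act on a smooth connected variety $V$ with a good quotient $\pi:V\to S$. Let $L$ be a linearised line bundle. A point $x$ is *semistable* if, over some affine neighbourhood of $\pi(x)$, a positive power of $L$ has an invariant section not vanishing at $x$.

We call $L$ *generic* if the semistable locus $V^{ss}(L)$ is nonempty and has finite stabilisers. Then $\mathcal X_L=[V^{ss}(L)/G]$ is an orbifold over $S$.

We say that the action is *Calabi–Yau* if a positive power of the canonical bundle of the stack $[V/G]$ is pulled back from $S$. For example, a representation $G\to SL(V)$ is Calabi–Yau.

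**5.1 Theorem.** *If the action is Calabi–Yau and $L_+$, $L_-$ are generic, then*
$$h_S^{orb}(\mathcal X_{L_+})\cong h_S^{orb}(\mathcal X_{L_-}).$$

The proof rests on the next lemma. It combines Springer's contraction argument [Sp] with a decomposition of the diagonal in the manner of [ES].

**5.2 Lemma.** *Let $F$ be algebraically closed and let $N$ be a representation of a reductive group $H$. Let $U\subset N$ be open and stable under $H$ and under scalars, with $H$ acting properly and with quotient variety $X=U/H$. Let $A=\operatorname{Spec}\bigoplus_{i\ge0}R_i$ be a cone with $R_0=F$, and let $p:X\to A$ be proper and $\mathbb G_m$-equivariant.*

*Then for $C=p^{-1}(0)$, the motive $R\Gamma(C)$ is a direct sum of powers of $\mathbb L$.*

*Proof.* **Step 1.** We show that $R\Gamma(X,C)=0$. Let $\Gamma\subset\mathbb A^1\times X\times X$ be the closure of the set of points $(t,x,tx)$ with $t\ne0$. The action on $A$ extends to $t=0$, and $p(x')=t\,p(x)$ for all $(t,x,x')\in\Gamma$. Hence $\Gamma\to\mathbb A^1\times X$ is proper. It is an isomorphism over $t\neq0$.

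Put $D=(0\times X)\cup(\mathbb A^1\times C)$, and let $D'$ be its preimage in $\Gamma$. By proper excision and homotopy invariance,
$$R\Gamma(\Gamma,D')=R\Gamma(\mathbb A^1\times X,D)=0 .$$
The last projection sends $D'$ into $C$. So the identity of the pair $(X,C)$ factors through $(\Gamma,D')$, by way of $x\mapsto(1,x,x)$. This proves the claim.

**Step 2.** We now have $R\Gamma(X)\cong R\Gamma(C)$. The left side has weights $\geq0$ by 2.2(i). The right side has weights $\le0$ because $C$ is proper. So $R\Gamma(X)$ is a Chow motive.

Its identity therefore factors through finitely many maps $h(T)\otimes\mathbb L^j\to R\Gamma(X)$, with $T$ smooth and projective. By duality on $T$ and 2.2(ii), each such map is a cycle class on $T\times X$.

**Step 3.** By [EG, Theorem 3], $CH_*(T\times X)$ is the equivariant Chow group $CH^H_*(T\times U)$, up to a shift of degree. This is a quotient of
$$CH_*^H(T\times N)\cong CH_*^H(T)\cong CH_*(T)\otimes CH^*(BH).$$
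The last isomorphism is the projective bundle formula when $H$ is a torus. In general it follows by taking invariants under the Weyl group [EG, Proposition 6] and the group of components.

Thus every cycle class on $T\times X$ is a sum of exterior products. An exterior product defines a map which factors through a power of $\mathbb L$. By Step 2, $R\Gamma(X)$ is a summand of a sum of such powers, and so is itself such a sum. ∎

**5.3 Proposition.** *If $L$ is generic, then $h^{orb}_S(\mathcal X_L)$ is fibrewise finite.*

*Proof.* Extend scalars to an algebraic closure of $k(s)$, so that $s$ becomes a closed point.

**Step 1.** Let $H$ be the stabiliser of a point on the closed orbit in $\pi^{-1}(s)$, and let $N$ be the slice representation. By Luna's theorem [Lu],
$$\pi^{-1}(s)\cong G\times^H\mathcal N,$$
where $\mathcal N$ is the fibre of $N\to N/\!/H$ over $0$.

Let $\psi$ be the character by which $H$ acts on the fibre of $L$ at $0$. By reductivity, $L|_{\mathcal N}\otimes\psi^{-1}$ has an invariant section which is nonzero at $0$. This section vanishes nowhere, since every orbit closure in $\mathcal N$ contains $0$. Hence $L|_{\mathcal N}\cong\mathcal O\otimes\psi$.

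Semistability can be tested on closed invariant subschemes. Therefore the fibre of $\mathcal X_L$ over $s$ is the fibre of $[N^{ss}/H]\to N/\!/H$ over $0$, where $N^{ss}$ is taken with respect to $\psi$.

**Step 2.** The points of $N^{ss}$ with infinite stabiliser form a closed set, stable under $H\times\mathbb G_m$. Since $N^{ss}/\!/H\to N/\!/H$ is proper, this set has closed image in the cone $N/\!/H$. The image is stable under $\mathbb G_m$, and it misses $0$ by Step 1. So it is empty, and $H$ acts properly on $N^{ss}$.

**Step 3.** The coarse inertia space of $[N^{ss}/H]$ is the disjoint union of the varieties $(N^{ss})^g/Z_H(g)$, where $g$ runs over finitely many conjugacy classes of elements of finite order. The centraliser $Z_H(g)$ is reductive. The set $(N^{ss})^g$ is open in the representation $N^g$ and stable under scalars. Its quotient is proper over $N/\!/H$.

Lemma 5.2 applies to each of these varieties. By Step 1, their fibres over $0$ make up the fibre of $\coprod X_\alpha$ over $s$. ∎

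*Proof of 5.1.* The two orbifolds share the dense open substack
$$\mathcal U=[(V^{ss}(L_+)\cap V^{ss}(L_-))/G].$$
Normalise $\mathcal X_{L_+}\times_S\mathcal X_{L_-}$ in $\mathcal U$ and resolve singularities. This gives a smooth stack $\mathcal Z$ with proper morphisms $f_\pm:\mathcal Z\to\mathcal X_{L_\pm}$ which are isomorphisms over $\mathcal U$.

For some $m>0$, the Calabi–Yau condition gives an isomorphism between the bundles $f_\pm^*K_{\mathcal X_{L_\pm}}^{\otimes m}$ which is the identity on $\mathcal U$. So the two relative canonical divisors agree. Now apply 4.4 and 5.3. ∎

### Toroidal and spherical morphisms

**5.4 Proposition.** *Let $X\to S$ be a proper morphism of varieties. Suppose that over $\bar k$, étale locally on $S$, it is a base change of a morphism $X'\to S'$ which is equivariant for a solvable linear group $B$ having finitely many orbits on $X'$. Then $h_S(X)$ is fibrewise finite.*

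*Proof.* A geometric fibre is a fibre $X'_{s'}$. Each $B$-orbit meets it in at most one orbit of the stabiliser $B_{s'}$. A homogeneous space under a solvable linear group is a finite disjoint union of varieties $\mathbb A^a\times\mathbb G_m^b$. So the fibre is stratified by such varieties. ∎

This covers toric and spherical morphisms, with $B$ a torus or a Borel subgroup. For instance, take a Calabi–Yau complete intersection in a projective toric variety. All its smooth crepant resolutions induced by projective subdivisions of the fan have the same Chow motive, even when the intermediate models are singular.

### Tilting bundles

**5.5 Proposition.** *Let $X$ be a smooth variety, projective over $S$. If $X$ has a tilting bundle over each member of an affine open cover of $S$, then $h_S(X)$ is fibrewise finite.*

*Proof.* We may assume that $S$ is affine. Extend scalars to $F=\overline{k(s)}$, and let $C$ be the fibre over $s$. Let $\Lambda$ be the endomorphism algebra of the tilting bundle. It is finite over $\mathcal O(S)$.

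For any extension $F'/F$, the tilting equivalence identifies complexes on $X_{F'}$ supported on $C_{F'}$ with complexes of $\Lambda_{F'}$-modules supported at $s$. There are finitely many simple $\Lambda$-modules at $s$, and they are absolutely simple. By dévissage, $G_*(C_{F'})$ is a free $K_*(F')$-module on a basis of $G_0(C)$.

By Riemann–Roch for higher Chow groups [Bl], $CH_*(C_{F'},*)$ is then a free $CH^*(F',*)$-module on a basis of $CH_*(C)$. Choose this basis to be homogeneous. It defines a map from a sum of powers of $\mathbb L$ to the Borel–Moore motive of $C$.

The cone of this map has no motivic homology over any $F'$, so it is zero [To, §6]. Since $C$ is proper, $R\Gamma(C)$ is dual to its Borel–Moore motive. It is therefore a sum of powers of $\mathbb L$. ∎

Propositions 5.3, 5.4 and 5.5 prove Theorem 2.

## 6. Phases

The isomorphism of 5.1 is defined over $S$, so it survives the introduction of a potential. We explain this, then compute the motive of a geometric phase to obtain Theorem 3.

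**6.1 Definition.** Let $\mathcal X$ be an orbifold over $S$ and let $W$ be a regular function on $S$. Writing $W_\alpha$ for its pullback to $X_\alpha$, put
$$h(\mathcal X,W)=\bigoplus_\alpha R\Gamma\bigl(X_\alpha,W_\alpha^{-1}(1)\bigr)\otimes\mathbb L^{a(\alpha)} .$$

A Calabi–Yau gauged linear sigma model has a representation $G\to SL(V)$ and an invariant quasihomogeneous polynomial $W$. Its *orbifold phases* are the pairs $(\mathcal X_L,W)$, where $L$ is given by a generic character and $S=V/\!/G$. The Betti realisation of $h(\mathcal X_L,W)$ is the state space of [FJR], up to an overall shift of grading.

**6.2 Theorem.** *Under the hypotheses of 5.1, for every regular function $W$ on $S$,*
$$h(\mathcal X_{L_+},W)\cong h(\mathcal X_{L_-},W).$$

*Proof.* Let $j$ be the inclusion of $S\setminus W^{-1}(1)$, and let $a$ be the structure map of $S$. Proper base change gives
$$h(\mathcal X,W)=a_*j_!j^*h_S^{orb}(\mathcal X).$$
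Apply this functor to 5.1. ∎

We call $(\mathcal X,W)$ *geometric* if it has the following form. The stack $\mathcal X$ is the total space of $E^\vee$, where $E$ is a vector bundle of rank $r$ on a smooth Deligne–Mumford stack $\mathcal B$. The function $W$ is the pairing with a section $\sigma$ of $E$. This section is transverse to the zero section, and its zero locus $\mathcal Z$ is nonempty with projective coarse space. We write $h^{orb}(\mathcal Z)$ for the orbifold motive of $\mathcal Z$ over $k$.

The next lemma is the usual Cayley trick.

**6.3 Lemma.** *If $(\mathcal X,W)$ is geometric, then $h(\mathcal X,W)\cong h^{orb}(\mathcal Z)\otimes\mathbb L^r$.*

*Proof.* Let $\mathcal B_\beta$ be a component of the inertia stack of $\mathcal B$, and let $E^\beta$ be the invariant part of $E$ on it. The corresponding component for $\mathcal X$ is the total space of $(E^\beta)^\vee$. The section $\sigma$ restricts to a transverse section of $E^\beta$. Its zero locus $\mathcal Z_\beta$ is the part of the inertia stack of $\mathcal Z$ lying in $\mathcal B_\beta$.

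On this component, the locus $W=1$ is a torsor under a vector bundle over $\mathcal B_\beta\setminus\mathcal Z_\beta$. Étale locally on the coarse base it has a section, so it is a vector bundle. The coarse space of a vector bundle contracts onto that of its base by scaling. Homotopy invariance and 2.2(iii) now give
$$R\Gamma\bigl(X_\beta,W_\beta^{-1}(1)\bigr)\cong R\Gamma_{Z_\beta}(B_\beta)\cong R\Gamma(Z_\beta)\otimes\mathbb L^{\operatorname{rk}E^\beta},$$
where the middle term is cohomology with supports.

Along $\mathcal Z_\beta$, the ages satisfy
$$a_{\mathcal X}=a_{\mathcal B}+\operatorname{age}E^\vee=a_{\mathcal Z}+\operatorname{age}E+\operatorname{age}E^\vee=a_{\mathcal Z}+r-\operatorname{rk}E^\beta .$$
So the total twist of $R\Gamma(Z_\beta)$ is $a_{\mathcal Z}+r$. Summing over $\beta$ proves the lemma. ∎

**6.4 Theorem.** *Under the hypotheses of 5.1, suppose that $(\mathcal X_{L_\pm},W)$ are both geometric, with zero loci $\mathcal Z_\pm$. Then*
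$$h^{orb}(\mathcal Z_+)\cong h^{orb}(\mathcal Z_-).$$
*In particular, if $\mathcal Z_\pm$ are smooth projective varieties, they have isomorphic Chow motives.*

*Proof.* By 6.2 and 6.3,
$$h^{orb}(\mathcal Z_+)\otimes\mathbb L^{r_+}\cong h^{orb}(\mathcal Z_-)\otimes\mathbb L^{r_-}.$$
The lowest nonzero cohomology of the two sides lies in degrees $2r_+$ and $2r_-$. Hence $r_+=r_-$, and we can remove the twist. ∎

For a torus $G$, the derived equivalences between geometric phases are those of [BFK], and they include the Batyrev–Nill double mirrors treated in [FK]. Whenever these phases are smooth projective varieties, 6.4 proves Orlov's conjecture for them. The proof does not use the equivalence, and it applies equally when $G$ is not abelian.
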